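\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Val}{\mathrm{Val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

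\title[Zhou valuations, multipliers and Jacobians]
{Zhou valuations, plurisubharmonic multipliers and Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ and $\psi$ be plurisubharmonic germs at the origin of $\mathbb{C}^n$. We prove that every valuation $\nu$ computing the integrability threshold of $e^{2\psi-2c\varphi}$ is quasimonomial. If $\nu$ is centered at the origin and $A(\nu)+\nu(\psi)=1$, we find polynomials $f_1,\ldots,f_n$, with Jacobian $J$, such that $\nu(f_j)\le n$ and $A(\nu)=\nu(f_1\cdots f_n)-\nu(J)$. This extends the strong Jonsson--Musta\c{t}\u{a} conjecture from ideals to arbitrary plurisubharmonic multipliers, with a bound depending only on the dimension. In particular, every Zhou valuation computes a jumping number of one polynomial of value at most $n^2$. We also show that the computing valuations need not lie on a single log resolution.
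\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $(\cO_o,\fm)$ be the ring of holomorphic germs at the origin $o\in\mathbb{C}^n$. We write $A(\nu)$ for the log discrepancy of a real valuation $\nu$ on $\cO_o$ (see \cite{JM12}), and $\Val$ for the set of valuations with $A(\nu)<+\infty$. We call $\nu$ \emph{centered} if $\nu(\fm)>0$. For a nonzero ideal $\fq$ and a graded sequence of ideals $\fa_\bullet$, the asymptotic jumping number is
\[\lct^{\fq}(\fa_\bullet)=\inf_{\nu}\frac{A(\nu)+\nu(\fq)}{\nu(\fa_\bullet)}.\]
Jonsson--Musta\c{t}\u{a} \cite{JM12,JM14} conjectured that some valuation attaining the infimum is quasimonomial (weak version), and that all of them are (strong version). They settled dimension two, and Xu \cite{Xu} proved the weak version for $\fq=(1)$.

Zhou weights and Zhou valuations were introduced by Bao--Guan--Mi--Yuan \cite{BGMY}. Bao--Guan--Yuan \cite[Theorem 1.6]{BGY} proved that a Zhou valuation $\nu$ related to $|\fq|^2$ attains the infimum for the sequence $\fa^\nu_m=\{f:\nu(f)\ge m\}$, provided that $A(\nu)$ is replaced by
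\[\mathscr{A}(\nu):=\sup_{\fq',\fa_\bullet}\big(\nu(\fa_\bullet)\,\lct^{\fq'}(\fa_\bullet)-\nu(\fq')\big)\le A(\nu),\]
where only finite jumping numbers are allowed in the supremum. They also showed that the jumping numbers of a plurisubharmonic function $\varphi\ge N\log|z|+O(1)$ are computed in this sense by Zhou valuations \cite[Theorem 1.8]{BGY}. Bao--Guan--Zhou \cite{BGZ} replaced $\mathscr{A}$ by $A$. Recently, Bao--Guan--Mi--Sun--Yuan--Zhou \cite{BGMSYZ} proved both versions of the conjecture, and showed that up to scaling the Zhou valuations are exactly the quasimonomial ones.

We go beyond these results in two respects. The ideal $\fq$ is replaced by an arbitrary plurisubharmonic function, and quasimonomiality is made effective, with a bound that depends only on $n$.

\subsection{Jumping numbers with a plurisubharmonic multiplier}
All plurisubharmonic germs are assumed not identically $-\infty$. For two such germs $\varphi,\psi$, put
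\[c_o^{\psi}(\varphi):=\sup\big\{c\ge0: e^{2\psi-2c\varphi}\text{ is integrable near }o\big\}.\]
For $\psi=\log|\fq|$ this is the usual jumping number $c_o^{\fq}(\varphi)$. For $\nu\in\Val$, put $\nu(\varphi):=\lim_{t\to+\infty}\nu(\cI(t\varphi)_o)/t$, where $\cI$ denotes the multiplier ideal. We write $J(f)$ for the Jacobian determinant of $f=(f_1,\ldots,f_n)$.

\begin{Theorem}\label{thm:main}
Assume that $c_o^\psi(\varphi)<+\infty$. Then
\begin{equation}\label{eq:min}
c_o^\psi(\varphi)=\min_{\nu\in\Val,\ \nu(\varphi)>0}\frac{A(\nu)+\nu(\psi)}{\nu(\varphi)}.
\end{equation}
Let $\nu$ be any valuation computing $c_o^\psi(\varphi)$, i.e.\ attaining the minimum, and put $S=A(\nu)+\nu(\psi)$.

$(1)$ The valuation $\nu$ is quasimonomial.

$(2)$ If $\nu$ is centered, there are polynomials $f_1,\ldots,f_n$ of degree at most $nS/\nu(\fm)$ such that
\begin{equation}\label{eq:chart}
\nu(f_j)\le nS\quad(1\le j\le n),\qquad A(\nu)=\nu(f_1\cdots f_n)-\nu(J(f)).
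\end{equation}
\end{Theorem}

Statements $(1)$ and $(2)$ also hold when $\varphi$, $\psi$, or both are replaced by graded sequences of ideals (Theorem \ref{thm:adm}). For $\psi=\log|\fq|$, statement $(1)$ is the theorem of \cite{BGMSYZ}, which we do not use. To our knowledge, statement $(2)$ has not appeared before even in that case.

The proof in \cite{BGMSYZ} relies on the strong openness property \cite{GZ1}, which fails for plurisubharmonic multipliers. For instance, if $n=1$, $\varphi=\log|z|$ and $\psi=\log|z|-\log(-\log|z|)$, then $c_o^\psi(\varphi)=2$, but $e^{2\psi-4\varphi}$ is integrable. Our main step is instead a bound for multipliers $|h|^{2/m}$ that is independent of $m$ (Proposition \ref{p:div}). It is proved with Wronskians on the graded ring of the valuation, which need not be finitely generated.

\subsection{Zhou valuations related to a plurisubharmonic multiplier}

\begin{Definition}
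A plurisubharmonic germ $\Phi$ is a \emph{Zhou weight related to $e^{2\psi}$} if

$(1)$ $\Phi\ge N\log|z|+O(1)$ for some $N$, and $c_o^\psi(\Phi)\le1$;

$(2)$ every plurisubharmonic germ $\Phi'\ge\Phi+O(1)$ with $c_o^\psi(\Phi')\le1$ satisfies $\Phi'=\Phi+O(1)$.

Put $\sigma(u,\Phi):=\sup\{c\ge0:u\le c\Phi+O(1)\}$. The function $f\mapsto\sigma(\log|f|,\Phi)$ is called a \emph{Zhou valuation related to $e^{2\psi}$}.
\end{Definition}

By strong openness, for $\psi=\log|\fq|$ these are the Zhou weights and valuations related to $|\fq|^2$ of \cite{BGMY}. The next theorem contains \cite[Theorems 1.6 and 1.8]{BGY}.

\begin{Theorem}\label{thm:zhou}
Let $\psi$ be any plurisubharmonic germ.

$(1)$ Every Zhou valuation $\nu$ related to $e^{2\psi}$ is a centered quasimonomial valuation, and $\mathscr{A}(\nu)=A(\nu)=1-\nu(\psi)$. Moreover,
\[\inf_{w}\frac{A(w)+w(\psi)}{w(\fa^\nu_\bullet)}=1,\]
and the infimum is attained exactly at the positive multiples of $\nu$.

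$(2)$ For every such $\nu$ there are polynomials $f_1,\ldots,f_n$ with $\nu(f_j)\le n$ such that $\nu$ computes the jumping number $c_o^{J(f)}(\log|f_1\cdots f_n|)=1$.

$(3)$ If $\varphi\ge N\log|z|+O(1)$ and $c_o^\psi(\varphi)<+\infty$, then some Zhou valuation related to $e^{2\psi}$ computes $c_o^\psi(\varphi)$.
\end{Theorem}

\subsection{Limits and examples}
The cone of Zhou valuations is dense among the centered valuations \cite[Corollary 1.15]{BGY}. The uniform bound shows that the situation changes when the normalization is kept.

\begin{Corollary}\label{c:limit}
Let $\nu_i$ be a net of Zhou valuations related to $e^{2\psi_i}$, with arbitrary $\psi_i$. If $\nu_i$ converges pointwise to a centered valuation $\nu$, then $\nu$ is quasimonomial.
\end{Corollary}

One might hope to monomialize all the computing valuations at once. This is not possible.

\begin{Proposition}\label{p:example}
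On $\mathbb{C}^3$ there are plurisubharmonic germs $\psi$ and $\varphi\ge11\log|z|$ such that no log-smooth pair $(Y,D)$ over $\operatorname{Spec}\cO_o$ has all the valuations computing $c_o^\psi(\varphi)$ in its cone complex $\QM(Y,D)$.
\end{Proposition}

The factor $n$ in \eqref{eq:chart} cannot be replaced by a number smaller than $1$ (Remark \ref{r:lower}). We do not determine its optimal value.

\section{Preparations}

\subsection{Log discrepancies and Jacobians}
We use the following facts from \cite[Section 5]{JM12}. On a regular excellent scheme $X$ over $\mathbb{Q}$,
\[A(w)=\sup_{(Y,D)}w(K_{Y/X}+D),\]
the supremum being over log-smooth pairs over $X$. If $A(w)<+\infty$, a pair attains it if and only if $w\in\QM(Y,D)$. The function $A$ is lower semicontinuous, and $A(w)$ depends only on the local ring at the center of $w$. For each nonzero ideal $\fc$ there is $C$ with $w(\fc)\le CA(w)$ for all $w$. If $w$ is centered at the origin of an affine space, then $w(g)\le A(w)\ord_0g$. Finally, quasimonomial valuations are exactly the Abhyankar valuations \cite[Proposition 3.7]{JM12}.

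Let $X$ be a smooth variety over a field $k$ of characteristic zero, with \'etale coordinates $x_1,\ldots,x_n$. For rational functions $g=(g_1,\ldots,g_n)$ with $J(g)\ne0$, put
\[\Delta_w(g):=w(g_1\cdots g_n)-w(J(g)).\]
The following formula is the description of $A$ by the K\"ahler seminorm (compare \cite{Tem}).

\begin{Lemma}\label{l:jac}
If $w$ has a center on $X$, then $A(w)=\sup_g\Delta_w(g)$. If the supremum is attained, then $w$ is quasimonomial.
\end{Lemma}

\begin{proof}
Given $g$, choose $(Y,D)$ such that $D$ contains the zeros and poles of the $g_i$. The form $\bigwedge d\log g_i$ is a section of $K_Y+D$, so
$\Delta_w(g)\le w(K_{Y/X}+D)\le A(w)$.
Equality throughout forces $w\in\QM(Y,D)$. Conversely, given $(Y,D)$, choose $g$ such that $\bigwedge d\log g_i$ generates $K_Y+D$ at the center of $w$. Then $\Delta_w(g)=w(K_{Y/X}+D)$.
\end{proof}

\begin{Remark}\label{r:trunc}
Suppose that $\Delta_w(f)=A(w)$. By the lemma, adding to $f_j$ a function of larger value changes $J(f)$ by a function of value larger than $w(J(f))$, so the equality persists. In particular, if $w$ is centered at the origin and the $f_j$ are polynomials with $w(f_j)\le L$, we may delete their terms of degree greater than $L/w(\fm)$.
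\end{Remark}

The next proof uses generic limits in the form of ultraproducts, as in \cite{dFM}.

\begin{Lemma}\label{l:unif}
Let $k$ be algebraically closed, and let $v$ and a net $w_i$ be valuations centered at the origin of $\mathbb{A}^n_k$. Suppose that $w_i\to v$ pointwise and $\limsup A(w_i)\le A(v)<+\infty$. Then, for each $L$, the convergence is uniform on the nonzero polynomials of degree at most $L$.
\end{Lemma}

\begin{proof}
Fix an ultrafilter containing the tails of the net, and let $k^*$ be the corresponding ultrapower of $k$. A nonzero $g\in k^*[x]$ is represented by polynomials $g_i$ of bounded degree. Put $w^*(g)=\lim w_i(g_i)$, which is finite since $w_i(g_i)\le A(w_i)\ord_0g_i$. This is a valuation, trivial on $k^*$, which extends $v$. By Lemma \ref{l:jac},
\begin{equation}\label{eq:ultra}
A(w^*)\le\lim A(w_i)\le A(v).
\end{equation}
The constant net $v$ gives another extension $v^*$ with the same properties. It suffices to show that such an extension is unique, for then $\lim(w_i(g_i)-v(g_i))=0$ for all choices of the ultrafilter and of the $g_i$.

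Let $k_1\subset k^*$ be finitely generated over $k$. Write $k_1=k(B)$, where $B$ is smooth with \'etale coordinates $c_1,\ldots,c_e$. The restriction of $w^*$ to $k_1(x)$ has log discrepancy at most $A(v)$ on $\mathbb{A}^n_{k_1}$, by Lemma \ref{l:jac}. The same then holds on $B\times\mathbb{A}^n$, because its center lies in the generic fiber. Apply Lemma \ref{l:jac} on $B\times\mathbb{A}^n$ to $(c_1,\ldots,c_e,u_1,\ldots,u_n)$, with $u_j\in k(x)$ and with $c_l$ replaced by $g\in k_1[x]$. This gives
\[w^*(g)-w^*(\partial g/\partial c_l)+\Delta_v(u)\le A(v).\]
Taking the supremum over $u$, we get $w^*(\partial g/\partial c_l)\ge w^*(g)$.

Let $e_1,\ldots,e_N\in k[x]$ have the same value $\beta$ under $v$ and linearly independent initial forms. Suppose that $w^*(\sum b_je_j)>\beta$ for some $b_j\in k_1$, not all zero. Choose such a relation of minimal length, with one coefficient equal to $1$. Its derivatives in the $c_l$ are shorter relations, so they vanish. Hence all $b_j$ lie in $k$, a contradiction. Therefore, for any polynomials $e_j\in k[x]$ with linearly independent initial forms,
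\[w^*\Big(\sum b_je_j\Big)=\min_{b_j\ne0}v(e_j)\qquad(b_j\in k^*).\]
The polynomials of degree at most $L$ have a basis of this kind for every $L$, so $w^*$ is unique.
\end{proof}

\subsection{Some results about plurisubharmonic functions}
For a plurisubharmonic germ $u$ and $t>0$, put $u_t=\frac1t\log|\cI(tu)_o|$. By definition $e^{2t(u_t-u)}$ is integrable, and by Demailly's approximation theorem $u\le u_t+O(1)$ (see \cite{Dem}). By subadditivity \cite{DEL}, $\nu(u)=\sup_t\nu(\cI(tu)_o)/t$. We also recall the criterion obtained from a log resolution: for real $a_i$ and nonzero ideals $\fc_i$,
\begin{equation}\label{eq:crit}
\prod|\fc_i|^{2a_i}\text{ is integrable}\iff A(\nu)+\sum a_i\nu(\fc_i)>0\text{ for all nontrivial }\nu\in\Val.
\end{equation}
The following facts are standard (see \cite{BFJ,JM14}).

\begin{Lemma}\label{l:psh}
Let $\nu\in\Val$.

$(1)$ $\nu(u)-A(\nu)/t\le\nu(\cI(tu)_o)/t\le\nu(u)$.

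$(2)$ If $u\le u'+O(1)$, then $\nu(u)\ge\nu(u')$. For $c_i\ge0$ we have $\nu(\sum c_i\log|\fc_i|)=\sum c_i\nu(\fc_i)$.

$(3)$ $\nu(\max\{u,u'\})=\min\{\nu(u),\nu(u')\}$.

$(4)$ If $u^{(i)}$ increases to $u$ almost everywhere near $o$, then $\nu(u^{(i)})\to\nu(u)$.
\end{Lemma}

\begin{proof}
For $(1)$, apply \eqref{eq:crit} to $\cI(tu)_o\subset\cI(tu_s)_o$ and let $s\to+\infty$. In $(2)$, the first assertion is clear. The second follows from \eqref{eq:crit} and $\prod\fc_i^{\lceil tc_i\rceil}\subset\cI(t\sum c_i\log|\fc_i|)_o$. For $(3)$, use $(1)$, $(2)$ and
\[\max\{u,u'\}\le\tfrac1t\log|\cI(tu)_o+\cI(tu')_o|+O(1).\]
For $(4)$, the theorem of Guan--Zhou \cite{GZ1,GZ2} gives $\cI(tu^{(i)})_o=\cI(tu)_o$ for large $i$, and we apply $(1)$.
\end{proof}

\begin{Lemma}\label{l:formula}
The number $c_o^\psi(\varphi)$ is the infimum of the quotients in \eqref{eq:min}. If it is finite, the infimum is attained.
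\end{Lemma}

\begin{proof}
Suppose that $e^{2\psi-2c\varphi}$ is integrable, and put $\theta=t/(t+1)$. By H\"older's inequality,
\[e^{2\theta(\psi_t-c\varphi_t)}=\big(e^{2\psi-2c\varphi_t}\big)^\theta\big(e^{2t(\psi_t-\psi)}\big)^{1-\theta}\]
is integrable. Applying \eqref{eq:crit} and letting $t\to+\infty$, we get $A(\nu)+\nu(\psi)\ge c\,\nu(\varphi)$ for all $\nu$.

Conversely, suppose that $A(\nu)+\nu(\psi)\ge c'\nu(\varphi)$ for all $\nu$, and let $0<c<c'$. For large $t$ and every nontrivial $\nu$,
\[\Big(1-\frac ct\Big)A(\nu)+\nu(\psi_t)\ge\Big(1-\frac{c+1}t\Big)\big(A(\nu)+\nu(\psi)\big)>c\,\nu(\varphi_t).\]
So $e^{2(\psi_t-c\varphi_t)}\in L^{t/(t-c)}$ by \eqref{eq:crit}. Also $e^{2c(\varphi_t-\varphi)}\in L^{t/c}$. Their product is integrable, and it dominates a positive multiple of $e^{2\psi-2c\varphi}$.

Each set $\{A\le M\}$ is compact for pointwise convergence, since it is closed and each $\nu(f)$ is bounded on it. By Lemma \ref{l:psh}$(1)$, $\nu(\varphi)$ and $\nu(\psi)$ are continuous on it. A minimizing sequence with $\nu(\varphi)=1$ therefore has a cluster point, and this point attains the infimum.
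\end{proof}

\section{The divisorial case}

In this section $k$ is algebraically closed of characteristic zero, $k[x]=k[x_1,\ldots,x_n]$, and ``centered'' means centered at the origin.

\begin{Proposition}\label{p:div}
Let $v=\ord_E$ be a centered divisorial valuation. Let $h\in k[x]$ and the ideal $\fa\subset k[x]$ be nonzero, and let $m$ be a positive integer. Assume that
\begin{equation}\label{eq:hyp}
mA(w)+w(h)\ge w(\fa)
\end{equation}
for all centered divisorial $w$, with equality for $w=v$. Put $S=A(v)+v(h)/m$. Then there are $f_1,\ldots,f_n\in k[x]$ with $v(f_j)\le nS$ and $\Delta_v(f)=A(v)$.
\end{Proposition}

For $n=1$ we take $f_1=x_1$. From now on $n\ge2$.

\subsection{Triangular coordinates and Wronskians}
Let $\mathcal{R}=\bigoplus_{d\ge0}\mathcal{R}_d$ be the graded ring of $v$ on $k[x]$, and let $\cK$ be its fraction field. Write $\bar g$ for the initial form of $g$. The spaces $W_d=\bigoplus_{i\le d}\mathcal{R}_i$ are finite dimensional.

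The graded ring of $v$ on $k(x)$ is $k(E)[\tau^{\pm1}]$, where $\tau$ is the initial form of a uniformizer. The map $d\log g\mapsto d\log\bar g$ identifies the fiber of $\Omega^1(\log E)$ at the generic point of $E$ with the space of $1$-forms of degree zero of this graded ring. Suppose that $P_1,\ldots,P_n$ have algebraically independent initial forms. By Nakayama's lemma, the $d\log P_i$ form a basis of $\Omega^1(\log E)$ at the generic point of $E$. Consequently:
\begin{enumerate}
\item[(a)] $\Delta_v(P)=A(v)$;
\item[(b)] $v(\partial g/\partial P_i)\ge v(g)-v(P_i)$ for all $g\in k(x)$, and the part of $\partial g/\partial P_i$ of degree $v(g)-v(P_i)$ is $\partial\bar g/\partial\bar P_i$.
\end{enumerate}
By (a), it suffices to prove that $W_{\lfloor nS\rfloor}$ contains $n$ algebraically independent elements.

The restriction of $v$ to $k(x_1,\ldots,x_j)$ is Abhyankar, so its graded ring has transcendence degree $j$. Put $P_1=x_1$. Inductively, choose $P_j\in k[x_1,\ldots,x_j]$ of least degree in $x_j$ such that $\bar P_j$ is transcendental over $k(\bar P_1,\ldots,\bar P_{j-1})$. Then $Q_j=\partial P_j/\partial x_j$ is nonzero, and $\bar Q_j$ is algebraic over that field. Put
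\[t_j=\bar P_j/\bar Q_j,\qquad\rho_j=v(P_j)-v(Q_j).\]
The $t_j$ form a transcendence basis of $\cK$. Since $dx=\prod(P_j/Q_j)\bigwedge d\log P_j$, the initial form of $dx=dx_1\wedge\cdots\wedge dx_n$ is
\[\omega=\prod t_j\bigwedge d\log\bar P_j=dt_1\wedge\cdots\wedge dt_n.\]

For $r$ coordinates, $N\ge1$ and $M=\binom{N+r}r$, the Wronskian of order $N$ is
\[\Wr(g_1,\ldots,g_M)=\det(\partial^\alpha g_l)_{|\alpha|\le N,\ 1\le l\le M}.\]
Multiplying all the $g_l$ by $u$ multiplies it by $u^M$. A change of the $r$ coordinates multiplies it by the $\kappa$-th power of the Jacobian, where $\kappa=NM/(r+1)$. Both rules follow by filtering the space of jets by order.

Fix $j$, and put
\[r=n-j,\qquad k'=k(t_1,\ldots,t_{j-1}),\qquad t=t_j.\]
Let $\Wr'$ and $J'$ denote the Wronskian and the Jacobian with respect to $t_{j+1},\ldots,t_n$. For $r=0$, $\Wr'$ is the identity and $J'=1$.

\begin{Lemma}\label{l:wr}
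For every $N$ and $d$, $\Wr'$ maps $(W_d)^M$ into $W_{Md}$.
\end{Lemma}

\begin{proof}
Let $I=\{j+1,\ldots,n\}$ and $g_1,\ldots,g_M\in k[x]$. The changes of coordinates are triangular, so
\[\Wr_{x_I}(g)=\Big(\prod_{i\in I}Q_i\Big)^\kappa\Wr_{P_I}(g),\qquad
\Wr'(\bar g)=\Big(\prod_{i\in I}\bar Q_i\Big)^\kappa\Wr_{\bar P_I}(\bar g).\]
By (b), $\Wr'(\bar g)$ is either zero or the initial form of the \emph{polynomial} $\Wr_{x_I}(g)$. In the latter case its degree is $\sum_lv(g_l)-\kappa\sum_{i\in I}\rho_i$. Applying (b) to the identity $1=\prod_{i\in I}Q_i\cdot\det(\partial x_i/\partial P_l)_{i,l\in I}$ gives $\sum_{i\in I}\rho_i\ge\sum_{i\in I}v(x_i)\ge0$. The lemma follows by multilinearity.
\end{proof}

The hypothesis \eqref{eq:hyp} enters only through the next lemma.

\begin{Lemma}\label{l:log}
There are finitely many nonzero $a\in\mathcal{R}_{mS}$, and finitely many $r$-tuples $y$ of nonzero elements of $\cK$ with $J'(y)\ne0$, with the following property. For every Krull valuation $F$ of $\cK$, trivial on $k'$ and with $F(t)<0$, one of the $a$ and one of the $y$ satisfy
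\begin{equation}\label{eq:log}
F(\bar h)+mF(t)\ge F(a)+mF\Big(\frac{J'(y)}{y_1\cdots y_r}\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Take a log resolution $(Y,D)$ of $h\fa\fm$ with $E\subset D$. Let $D_i$ be another component of $D$ meeting $E$. Apply \eqref{eq:hyp} to the blow-up of a component of $E\cap D_i$, and subtract the equality for $E$. This gives \eqref{eq:hyp} for $\ord_{D_i}$. Hence, near every point of $E$,
\[h\,(dx)^{\otimes m}=a'\,u\,\Big(\bigwedge d\log g_i\Big)^{\otimes m}.\]
Here $a'\in\fa$ generates $\fa\cO_Y$, the form $\bigwedge d\log g_i$ generates $K_Y+D$, and $u$ is regular. We have $v(a')=mS$ and $v(u)=0$. Finitely many such neighborhoods cover $E$. Taking initial forms gives
\[\bar h\,\omega^{\otimes m}=\bar a'\,u|_E\,\Big(\bigwedge d\log\bar g_i\Big)^{\otimes m}.\]

Let $Z$ be a smooth projective model of $\cK$ which maps to $E$ and on which $t_1,\ldots,t_j$ are morphisms to $\mathbb{P}^1$. Choose it with a simple normal crossing divisor $D_Z$ containing the zeros and poles of $t$ and of all the $\bar g_i$ that occur. Then near each point of $Z$, the form $\bar h\omega^{\otimes m}$ is a section of $a\cdot\cO_Z(m(K_Z+D_Z))$ for one of the $a=\bar a'$.

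Let $\xi$ be the center of $F$ on $Z$. It lies in the generic fiber of $(t_1,\ldots,t_{j-1})$ and in the polar divisor of $t$. By generic smoothness, $dt_1,\ldots,dt_{j-1}$ are independent at $\xi$ on the stratum of $D_Z$ through $\xi$. The form $d\log t$ has a nonzero residue at $\xi$. These $j$ forms can therefore be completed by forms $d\log y_1,\ldots,d\log y_r$ to a basis of $\Omega^1_Z(\log D_Z)$ at $\xi$. Being a basis is an open condition, so finitely many tuples $y$ suffice for all $\xi$. The wedge product of this basis is $J'(y)\omega/(t\,y_1\cdots y_r)$, and \eqref{eq:log} follows.
\end{proof}

\subsection{Growth of the coordinates}
We now discard the last term of \eqref{eq:log}. The argument is in the spirit of Seidenberg's theorem that derivations extend to the normalization \cite{Sei}. Wronskians of high order make up for the lack of finite generation.

\begin{Lemma}\label{l:growth}
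For every $\eps>0$ there are positive integers $d,N$ with $d\le N(S+\eps)$, and a nonzero $q\in\cK$, such that $qt^i\in k'\cdot W_d$ for $0\le i\le N$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a spectral valuation.}
Let $O\subset k'(t)$ be the local ring at $t=\infty$, and let $s$ be a new variable. Consider the subrings of $\cK[s]$
\[\Lambda=\bigoplus_{d\ge0}O\cdot W_d\,s^d,\qquad\mathcal{A}=\Lambda[t].\]
For $g\in\mathcal{A}$, put
\[\lambda_0(g)=\sup\{i\in\mathbb{Z}:t^ig\in\Lambda\},\qquad\lambda(g)=\lim_{N\to\infty}\lambda_0(g^N)/N.\]
Then $e^{-\lambda_0}$ is a submultiplicative norm on the $k'(t)$-algebra $\mathcal{A}$. By the spectral radius formula \cite[Theorem 1.3.1]{Ber},
\[\lambda(g)=\min_{F\in\mathcal{M}}F(g),\]
where $\mathcal{M}$ is the compact set of real semivaluations $F\ge\lambda_0$ on $\mathcal{A}$. Each $F\in\mathcal{M}$ is nonnegative on $\Lambda$, is trivial on $k'$, and has $F(t)=-1$.

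We note that $\lambda(g)<+\infty$ for $g\ne0$. Indeed, let $F_0$ be a divisorial valuation of $\cK$, trivial on $k'$, with $F_0(t)=-1$. The functions in $\tau^{-d}\mathcal{R}_d\subset k(E)$ have poles bounded by $d$ times a fixed divisor on $E$. So $F_0\ge-Cd$ on $W_d$ for some $C$. The Gauss extension of $F_0$ giving $s$ the value $C$ lies in $\mathcal{M}$, and it is finite on nonzero elements.

\emph{Step 2: a Jacobian inequality for $\lambda$.}
For nonzero $g_0,\ldots,g_r\in W_ds^d$, let
\[\mathcal{J}=g_0^{r+1}J'(g_1/g_0,\ldots,g_r/g_0)\]
be their Wronskian of order one. It lies in $W_{(r+1)d}\,s^{(r+1)d}$ by Lemma \ref{l:wr}. We claim that
\begin{equation}\label{eq:lam}
\lambda(\mathcal{J})\ge\lambda(g_0)+\cdots+\lambda(g_r).
\end{equation}
By the two transformation rules, the Wronskian of order $N$ of the $M$ monomials $g^\alpha$ with $|\alpha|=N$ is a nonzero constant times $\mathcal{J}^\kappa$. The Wronskian is $k'(t)$-multilinear, and it preserves $\Lambda$ by Lemma \ref{l:wr}. Each of the $r+1$ exponents $\alpha_l$ has sum $\kappa$ over all $\alpha$. Thus
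\[\kappa\lambda(\mathcal{J})\ge\sum_{|\alpha|=N}\sum_{l=0}^r\lambda_0(g_l^{\alpha_l})\ge\kappa\sum_{l=0}^r\lambda(g_l)-M\cdot o(N).\]
Dividing by $\kappa=NM/(r+1)$ and letting $N\to\infty$ proves \eqref{eq:lam}.

\emph{Step 3: the inequality at a generic minimizer.}
Write each tuple $y$ of Lemma \ref{l:log} as $(g_1/g_0,\ldots,g_r/g_0)$ with $g_l\in W_ds^d$ for some $d$. Then $J'(y)/(y_1\cdots y_r)=\mathcal{J}/(g_0\cdots g_r)$. Let $\cT\subset\Lambda$ be the finite set consisting of $H=\bar hs^{mS}$, the elements $as^{mS}$, and all these $g_l$ and $\mathcal{J}$. For $\gamma\in\mathbb{R}_{>0}^{\cT}$, put
\[\Theta(\gamma)=\min_{F\in\mathcal{M}}\sum_{g\in\cT}\gamma_gF(g).\]
This function is finite, concave and homogeneous. For integral $\gamma$ it equals $\lambda(u)$, where $u=\prod g^{\gamma_g}$. Applying \eqref{eq:lam} to $ug_0,\ldots,ug_r$, and writing $e_g$ for the coordinate vectors, we obtain for integral $\gamma$
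\begin{equation}\label{eq:incr}
(r+1)\Big(\Theta\big(\gamma+\tfrac1{r+1}e_{\mathcal{J}}\big)-\Theta(\gamma)\Big)\ge\sum_{l=0}^r\big(\Theta(\gamma+e_{g_l})-\Theta(\gamma)\big).
\end{equation}

Now let $\gamma$ be a point where $\Theta$ is differentiable, and let $F$ attain the minimum at $\gamma$. Then $F$ is finite on $\cT$, and $(F(g))_{g\in\cT}=\nabla\Theta(\gamma)$. The supergradients of a concave function at points tending to $\gamma$ converge to $\nabla\Theta(\gamma)$. So applying \eqref{eq:incr} at integral points $\gamma^{(N)}$ with $\gamma^{(N)}/N\to\gamma$ gives
\[F(\mathcal{J})\ge F(g_0)+\cdots+F(g_r)\]
for each of the finitely many tuples.

Let $\mathfrak{p}$ be the kernel of $F$. Choose a valuation ring of $\cK(s)$ dominating $\mathcal{A}_{\mathfrak{p}}$, and compose it with an extension of $F$ to its residue field. This gives a Krull valuation which agrees with $F$ on $\mathcal{A}\setminus\mathfrak{p}$. Applying \eqref{eq:log} to it, we find
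\[F(H)\ge m+F(as^{mS})\ge m.\]
Since $F\ge0$ on $\cT$, we get $\Theta(\gamma)\ge m\gamma_H$. Point of differentiability are dense, so this holds for all $\gamma\in\mathbb{R}^{\cT}_{>0}$.

\emph{Step 4: conclusion.}
The element $H^L\prod_{g\in\cT}g$ has $\lambda\ge Lm$, and its degree in $s$ is $LmS+O(1)$. Take $L$ large, and then a high power of this element. We obtain a nonzero $q_1\in W_{d_1}$ and an integer $N_1$ with
\[t^{N_1}q_1\in O\cdot W_{d_1},\qquad d_1\le N_1(S+\eps/2),\]
where $d_1$ is so large that $W_{d_1}$ generates $\cK$.

Let $F$ be a Krull valuation of $\cK$ trivial on $k'$. If $F(t)<0$, then $F\ge0$ on $O$. So, whatever the sign of $F(t)$, we have $F(q_1t^i)\ge\min F(W_{d_1})$ for $0\le i\le N_1$. Hence the elements $q_1t^is^{d_1}$ lie in the normalization of the finitely generated algebra $k'[W_{d_1}s^{d_1}]$. Let $q_0s^{l_0d_1}$ be a nonzero homogeneous element of the conductor. Then
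\[q_0q_1^l\,t^i\in k'\cdot W_{(l+l_0)d_1}\qquad(0\le i\le lN_1).\]
For large $l$ this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:div}}
We pass from Lemma \ref{l:growth} to elements of small degree by local vanishing. This is an algebraic form of the lifting of interior points of Okounkov bodies (compare \cite{WN}).

\begin{proof}[Proof of Proposition \ref{p:div}]
Put $\ell=\lfloor v(x_1)+nS\rfloor+1$, and choose $\eps>0$ with $v(x_1)+n(S+\eps)<\ell$. Put
\[e=\ell-A(v)-1.\]
Since $v(x_1)\le A(v)$, we have $e\le nS$.

\emph{Step 1: almost monomial functions.}
On $X'=\operatorname{Spec}k[x,s]$, let $v'=\ord_{E'}$ be the Gauss extension of $v$ with $v'(s)=1$. Its log discrepancy is $A(v)+1$. Its residue field is $\cK$, with $g/s^{v(g)}$ corresponding to $\bar g$. The space $W_d$ consists exactly of the residues of $G/s^d$, for $G\in k[x,s]$ with $v'(G)\ge d$.

For $j\ge2$, let $d_j,N_j,q_j$ be given by Lemma \ref{l:growth}. Take a smooth projective birational model $Y'\to X'$ containing $E'$, and a general closed point $p\in E'$. Put $c_j=t_j(p)$. Then
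\[\zeta=(s,z_1,\ldots,z_n),\qquad z_j=\frac{P_j}{s^{\rho_j}Q_j}-c_j,\]
is a coordinate system at $p$, and $dx\wedge ds$ is a unit times $s^{A(v)}ds\wedge dz$.

Write $q_j(t_j-c_j)^{N_j}$ as a combination of elements of $W_{d_j}$ with coefficients in $k(t_1,\ldots,t_{j-1})$, and replace the coefficients by their values at $p$. Lifting the result gives $G_j\in k[x,s]$ with
\[G_j/s^{d_j}\equiv(\text{unit})\cdot z_j^{N_j}\mod(s,z_1,\ldots,z_{j-1}).\]
The same holds for $j=1$, with $G_1=x_1-c_1s^{v(x_1)}$, $d_1=v(x_1)$ and $N_1=1$. Put $G_0=s$.

Choose positive integers $\alpha_0\gg\alpha_1\gg\cdots\gg\alpha_n=1$, and let $w=\ord_T$ be the monomial valuation at $p$ with weights $\alpha$. The $w$-initial form of $G_j$ is a constant multiple of $\zeta^{\mu_j}$, where $\zeta^{\mu_0}=s$ and $\zeta^{\mu_j}=s^{d_j}z_j^{N_j}$ for $j\ge1$. We also take $\alpha_0$ larger than the $(\alpha_1,\ldots,\alpha_n)$-weighted order at $p$ of every nonzero element of $W_e$.

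\emph{Step 2: lifting a monomial.}
Fix $j\ge2$, and define $\gamma$ by $\zeta^\gamma=s^\ell z_1\cdots z_n\cdot z_j$. Since
\[\sum_{i=1}^n\frac{d_i}{N_i}+\frac{d_j}{N_j}\le v(x_1)+n(S+\eps)<\ell,\]
the point $\gamma$ is interior to the cone spanned by $\mu_0,\ldots,\mu_n$. In this cone, choose rational points $\gamma_l$ on the hyperplane $\langle\alpha,\cdot\rangle=\langle\alpha,\gamma\rangle$ whose convex hull is a neighborhood of $\gamma$ in the hyperplane. For a suitable integer $b>0$, each $b\gamma_l$ is the exponent of the initial form of a monomial in $G_0,\ldots,G_n$. Let $\fb$ be the ideal generated by these monomials, and put $\eta=\zeta^\gamma\bigwedge d\log\zeta_i$.

Take a projective log resolution $Y\to X'$ of $\fb$ dominating $Y'$, with a simple normal crossing divisor containing $T$ and the divisors of the $\zeta_i$, the $G_i$ and $\eta$. Write $\fb\cO_Y=\cO_Y(-bB)$. Let $\chi$ be the function on the cone complex which is linear on each cone and takes the value
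\[1+\ord_{T'}\eta-\ord_{T'}B\]
at each component $T'$. Then $\chi(w)=0$.

Let $T'\ne T$ meet $T$. Let $w'$ be monomial with weights $(1,\delta)$ along a component of $T\cap T'$, where $\delta>0$ is small, and put $\alpha'_i=w'(\zeta_i)$. Then $w'(G_i)=\langle\alpha',\mu_i\rangle$, so
\[\chi(w')=\Big(A_{Y'}(w')-\sum_i\alpha_i'\Big)+\Big(\langle\alpha',\gamma\rangle-\min_l\langle\alpha',\gamma_l\rangle\Big).\]
Both terms are nonnegative. The first vanishes only if $w'$ is monomial in $\zeta$, and the second only if $\alpha'$ is proportional to $\alpha$. Since $w'$ is not proportional to $w$, we get $\chi(w')>0$, and hence $\ord_{T'}\eta\ge\ord_{T'}\lfloor B\rfloor$.

Thus $\eta$ is a section of $K_Y+T-\lfloor B\rfloor$ near $T$, and it does not vanish identically on $T$. By local vanishing \cite[Section 9.4]{Laz}, $H^1(Y,K_Y-\lfloor B\rfloor)=0$. So $\eta|_T$ extends to a global section. As $T\le\lfloor B\rfloor$, this section has the form $f\,dx\wedge ds$ with $f\in k[x,s]$. The $w$-initial form of $f$ is then a nonzero multiple of $s^ez_j$.

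\emph{Step 3: conclusion.}
Clearly $v'(f)\le e$. If $v'(f)<e$, the residue of $f/s^{v'(f)}$ would be a nonzero element of $W_e$ of weighted order at least $\alpha_0$, which was excluded. So $v'(f)=e$, and $W_e$ contains an element with weighted initial form $z_j$ at $p$. This holds for each $j\ge2$. Moreover $t_1-c_1\in W_{v(x_1)}$ has initial form $z_1$. These $n$ elements of $W_{\lfloor nS\rfloor}$ are algebraically independent, which proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Call a function $\sP\ge0$ on $\Val$ \emph{admissible} if for every $\eps>0$ there are a nonzero ideal $\fc$ and an integer $d\ge1$ with
\[|\sP(w)-w(\fc)/d|\le\eps A(w)\qquad\text{for all }w\in\Val.\]
Up to sign, these are the quasi-plurisubharmonic functions of Hu \cite{Hu}. Positive multiples of admissible functions are admissible. The function $w\mapsto w(u)$ is admissible for plurisubharmonic $u$, by Lemma \ref{l:psh}. So is $w\mapsto w(\fa_\bullet)$ for a nonzero graded sequence, by \cite[Propositions 2.13 and 6.2]{JM12}.

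\begin{Theorem}\label{thm:adm}
Let $\sP,\sQ$ be admissible, and assume that $A+\sQ\ge\sP$ on $\Val$, with equality at a nontrivial valuation $\nu$. Then $\nu$ is quasimonomial. If $\nu$ is centered, then Theorem \ref{thm:main}$(2)$ holds with $S=A(\nu)+\sQ(\nu)$.
\end{Theorem}

\begin{proof}
\emph{Step 1: reduction to a polynomial ring.}
Let $\mathfrak{p}$ be the center of $\nu$, and write the completion of $(\cO_o)_{\mathfrak{p}}$ as $k_0[[x_1,\ldots,x_{n'}]]$. We use the following facts from \cite[Sections 3 and 5]{JM12}. The valuations of finite log discrepancy centered at the closed point of $(\cO_o)_{\mathfrak{p}}$, of $k_0[[x]]$, and of $k_0[x]_{(x)}$ correspond to each other bijectively. Log discrepancy and quasimonomiality are preserved by this correspondence, and by extension to $k[x]$, where $k$ is an algebraic closure of $k_0$.

Replace $\sP$ and $\sQ$ by their minima with $Lw(\mathfrak{p})$, for a large integer $L$. This preserves the inequality and the values at $\nu$. The approximating ideals become $\fc+\mathfrak{p}^{Ld}$, and in $k_0[[x]]$ these are generated by polynomials.

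We may therefore work with valuations centered at the origin of $\mathbb{A}^n_k$, renaming $n'$ as $n$. If $\nu$ was centered, we take $k=\mathbb{C}$ and $x=z$. By Lemma \ref{l:jac} and Remark \ref{r:trunc}, it suffices to prove \eqref{eq:chart}. Normalize $\nu(\fm)=1$.

\emph{Step 2: divisorial approximations.}
Let $\cT\subset k[x]\setminus\{0\}$ be a finite set, and let $\delta>0$. Choose rational numbers $c_g\ge0$ such that
\[\Pi(w):=\sum_{g\in\cT}|w(g)-c_gw(\fm)|\]
satisfies $\Pi(\nu)\le\delta$. Choose rational numbers $\eta\in(0,1]$ and $\eps\in(0,\delta]$ with $2\eta\sum c_g\le\delta$ and $4\eps A(\nu)\le\eta\delta$. Let $w(\fc)/d$ and $w(\fb)/d$ approximate $\sQ$ and $\sP$ within $\eps A$, and put
\[G(w)=(1+2\eps)A(w)+\frac{w(\fc)-w(\fb)}d.\]
Then $0\le A+\sQ-\sP\le G$, and $G(\nu)\le4\eps A(\nu)$.

We have $|a-b|=a+b-2\min\{a,b\}$. So $G+\eta\Pi$ is $(1+2\eps)A$ plus a rational combination of values of finitely many ideals. By passing to a common log resolution, we see that its minimum $\mu$ on $\{w(\fm)=1\}$ is rational and is attained at a divisorial valuation $v=v_{\cT,\delta}$. Comparison with $\nu$ gives $0\le\mu\le2\eta\delta$. Hence
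\begin{equation}\label{eq:near}
\Pi(v)\le2\delta,\qquad A(v)+\sQ(v)-\sP(v)\le2\delta.
\end{equation}

The function $G+\eta\Pi-\mu w(\fm)$ is nonnegative and vanishes at $v$. After division by $1+2\eps$, it has the form $A(w)+(w(\fc')-w(\fa))/m$ with ideals $\fc'$ and $\fa$, where
\[\frac{w(\fc')}m=\frac1{1+2\eps}\Big(\frac{w(\fc)}d+\eta\sum_{g\in\cT}\big(w(g)+c_gw(\fm)\big)\Big).\]
Choose $h\in\fc'$ with $v(h)=v(\fc')$. Then \eqref{eq:hyp} holds, with equality at $v$, and
\[S_v:=A(v)+v(h)/m\le(1+\eps)A(v)+\sQ(v)+3\delta.\]

\emph{Step 3: passage to the limit.}
Let $\cT$ increase and let $\delta\to0$. By \eqref{eq:near}, the net $v_{\cT,\delta}$ converges pointwise to $\nu$. Fix an approximation $\sP(w)\le w(\fb_0)/d_0+A(w)/2$. Together with \eqref{eq:near}, it shows that $A(v)$ is eventually bounded. Admissible functions are continuous on the sets where $A$ is bounded. So \eqref{eq:near} and lower semicontinuity give $A(v)\to A(\nu)$, and therefore $\limsup S_v\le S$.

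By Proposition \ref{p:div}, there are polynomials $f_j^v$ with $v(f_j^v)\le nS_v$ and $\Delta_v(f^v)=A(v)$. By Remark \ref{r:trunc}, we may eventually take them of degree at most $nS+1$. Lemma \ref{l:unif} now gives
\[\limsup\nu(f_j^v)\le nS,\qquad\lim\Delta_\nu(f^v)=A(\nu).\]
A valuation trivial on $k$ takes only finitely many values on a finite dimensional $k$-vector space. Hence $f^v$ eventually satisfies \eqref{eq:chart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Formula \eqref{eq:min} is Lemma \ref{l:formula}. For the rest, apply Theorem \ref{thm:adm} with $\sP(w)=c_o^\psi(\varphi)\,w(\varphi)$ and $\sQ(w)=w(\psi)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:zhou} and Corollary \ref{c:limit}}

\begin{proof}[Proof of Theorem \ref{thm:zhou}]
Let $\Phi$ be a Zhou weight related to $e^{2\psi}$, and put $c=c_o^\psi(\Phi)$. If $c<1$, maximality would give $c\Phi=\Phi+O(1)$, which is impossible because $\Phi$ is unbounded. So $c=1$. Let $\nu$ compute $c$, with $\nu(\Phi)=1$. Then $A(\nu)+\nu(\psi)=1$, and $\nu$ is centered because $\Phi\ge N\log|z|+O(1)$.

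If $\nu(u)\ge1$, then $\nu(\max\{u,\Phi\})=1$, so $c_o^\psi(\max\{u,\Phi\})\le1$ by \eqref{eq:min}. Maximality gives $u\le\Phi+O(1)$. Together with Lemma \ref{l:psh}$(2)$, this shows that
\[\sigma(u,\Phi)=\nu(u)\qquad\text{for all plurisubharmonic }u.\]
Thus $\nu$ is the Zhou valuation of $\Phi$. In particular, it is the only valuation with $\nu(\Phi)=1$ that computes $c_o^\psi(\Phi)$.

By Theorem \ref{thm:main}, $\nu$ is quasimonomial and satisfies \eqref{eq:chart} with $S=1$. As in Lemma \ref{l:jac}, $A(w)+w(J(f))\ge w(f_1\cdots f_n)$ for all $w\in\Val$, and equality holds at $\nu$. This proves $(2)$. Taking $\fq'=(J(f))$ and $\fa_m=(f_1\cdots f_n)^m$ in the definition of $\mathscr{A}$ gives $\mathscr{A}(\nu)=A(\nu)$.

We have $\nu(\fa_\bullet^\nu)=1$, and $w(\fa_\bullet^\nu)=1$ implies $w\ge\nu$ \cite[Lemma 2.4]{JM12}. For such $w\in\Val$,
\[A(w)+w(\psi)\ge w(\Phi)\ge\nu(\Phi)=1.\]
Equality throughout forces $w=\nu$, by the uniqueness just proved. This proves $(1)$.

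For $(3)$, rescale $\varphi$ so that $c_o^\psi(\varphi)=1$. Choose a computing valuation $\nu_0$ with $\nu_0(\varphi)=1$. It is centered. The set
\[\{w\ge\nu_0:A(w)+w(\psi)\le1\}\]
is compact and nonempty, so it has a maximal element $\nu$. Since $\nu(\varphi)\ge1$, the valuation $\nu$ computes $c_o^\psi(\varphi)$.

Let $\Phi$ be the regularized supremum of the plurisubharmonic functions $u\le0$ on the unit ball with $\nu(u)\ge1$. By Choquet's lemma and Lemma \ref{l:psh}$(3)$--$(4)$, $\nu(\Phi)\ge1$, so $c_o^\psi(\Phi)\le1$. Put $N'=1/\nu(\fm)$. Then $\Phi\ge N'\log|z|$.

Let $u$ be any germ with $\nu(u)\ge1$. For large $C$, the function $\max\{u-C,N'\log|z|\}$ on a small ball glues with $N'\log|z|$ outside that ball. The glued function belongs to the family defining $\Phi$, so $u\le\Phi+O(1)$. It follows that $\sigma(\cdot,\Phi)=\nu$.

Finally, suppose that $\Phi'\ge\Phi+O(1)$ and $c_o^\psi(\Phi')\le1$. Let $w$ compute $c_o^\psi(\Phi')$, with $w(\Phi')=1$. Then $A(w)+w(\psi)\le1$ and $w(\Phi)\ge1$. Since $\log|f|\le\nu(f)\Phi+O(1)$ for all $f$, we get $w\ge\nu$. By maximality, $w=\nu$. Hence $\nu(\Phi')=1$, and $\Phi'\le\Phi+O(1)$. So $\Phi$ is a Zhou weight related to $e^{2\psi}$.
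\end{proof}

\begin{proof}[Proof of Corollary \ref{c:limit}]
We have $A(\nu_i)\le1$, and so $A(\nu)\le1$. By Theorem \ref{thm:main}, there are tuples $f^i$ with $\Delta_{\nu_i}(f^i)=A(\nu_i)$, whose degrees are eventually at most $2n/\nu(\fm)$. Form the limit $w^*$ of the $\nu_i$ over an ultrapower of $\mathbb{C}$, as in Lemma \ref{l:unif}. The $f^i$ define a tuple $f$ with coefficients in a finitely generated field $k_1\supset\mathbb{C}$. The first inequality in \eqref{eq:ultra} gives
\[A(w^*)\le\lim A(\nu_i)=\Delta_{w^*}(f).\]
By Lemma \ref{l:jac}, the restriction of $w^*$ to $k_1(z)$ is Abhyankar over $k_1$. Being trivial on $k_1$, it is Abhyankar over $\mathbb{C}$. Its restriction $\nu$ to $\mathbb{C}(z)$ is then Abhyankar, hence quasimonomial.
\end{proof}

\section{Examples}

\begin{proof}[Proof of Proposition \ref{p:example}]
Let $\Sigma=\{1\}\cup\{1+1/i:i\ge1\}$. For $a\in\Sigma$, put $\lambda_a=a\log|z_1|+a^{-1}\log|z_2|$. Define
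\[\psi=\max_{a\in\Sigma}\lambda_a,\qquad
\varphi=\max\Big\{11\log|z|,\ \max_{a\in\Sigma}\big(\lambda_a+\log|z_1z_2(z_3-az_1)|\big)\Big\}.\]
These functions are plurisubharmonic because $\Sigma$ is compact. By Lemma \ref{l:psh}, their values under $w\in\Val$ are the infima of the values of the terms. Since $A(w)\ge w(z_1z_2(z_3-az_1))$ for every $a$, we have $w(\varphi)\le A(w)+w(\psi)$.

Each $a\ne1$ is isolated in $\Sigma$, so we can choose $0<\delta_a\le1$ with $\delta_a\le(b-a)^2/b$ for all $b\in\Sigma\setminus\{a\}$. Let $\nu_a$ be monomial in $(z_1,z_2,z_3-az_1)$, with weights $(1,a^2,1+\delta_a)$. Then $\nu_a(\lambda_b)=2a+(b-a)^2/b$, and therefore
\[\nu_a(\psi)=2a,\qquad\nu_a(\varphi)=2a+2+a^2+\delta_a=A(\nu_a)+\nu_a(\psi).\]
Thus $c_o^\psi(\varphi)=1$, and every $\nu_a$ computes it.

Consider a cone of some $\QM(Y,D)$, and expand $z_1$ and $z_3$ in its monomial coordinates. The Newton polyhedron spanned by the two supports has finitely many vertices. At each vertex, the coefficient of $z_3-az_1$ vanishes for at most one $a$. So for all but finitely many $a$, the equality $w(z_3-az_1)=\min\{w(z_1),w(z_3)\}$ holds on the whole cone. It fails for $w=\nu_a$. Hence each of the finitely many cones contains only finitely many $\nu_a$.
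\end{proof}

\begin{Remark}\label{r:lower}
Let $\psi=0$, and let $\nu$ be monomial with positive weights $\alpha_i$ of sum $1$. It computes $c_o^\psi(\varphi)$ for $\varphi=\max_i\alpha_i^{-1}\log|z_i|$, and $S=1$. Suppose that $\nu(f_j)<\alpha_n$ for all $j$. Then $\nu(\partial f_j/\partial z_n)>\nu(f_j)-\alpha_n$, while $\nu(\partial f_j/\partial z_i)\ge\nu(f_j)-\alpha_i$ for every $i$. Hence $\Delta_\nu(f)<A(\nu)$. Since $\alpha_n$ can be arbitrarily close to $1$, the optimal factor in \eqref{eq:chart} lies between $1$ and $n$.
\end{Remark}

\end{document}
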